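\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,paralist,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{Q}{Problem}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}\,}
\newcommand{\II}{\mathrm{II}}

\title{Positive Ricci curvature on simply connected $7$-manifolds\\ with second homology of odd order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed simply connected $7$-manifold admits a metric of positive Ricci curvature whenever its second homology group is finite of odd order. Nothing is assumed about the third homology group, the linking form, the cup products or the smooth structure. In particular, every simply connected $\Z/2$-homology $7$-sphere has such a metric.

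The main geometric tool is an equivariant surgery theorem for positive Ricci curvature, valid in all dimensions, in which the surgery locus may be knotted and linked at will. We use it to split the $7$-manifold into two convex pieces whose gluing map preserves an isotopy class of metrics of positive Ricci curvature.
\end{abstract}

\tableofcontents

\section{Introduction}

All manifolds are smooth, compact and oriented. Homology has integer coefficients unless others are shown. A metric is called \textbf{positive} if its Ricci curvature is positive, and a \textbf{class} is a path component of a space of positive metrics. The second fundamental form $\II$ of a boundary is positive for a Euclidean ball.

Simply connected rational homology $7$-spheres have long supplied Riemannian geometry with examples, among them many Sasaki--Einstein manifolds \cite{BGN}. Their topology is well understood in the $2$-connected case \cite{CNo}. Xu \cite{Xu} recently took up the case of torsion in $\pi_2$ and classified two minimal families, the $\mathcal G^3(\mathrm{Wu})$-like and the $\mathcal G^3_p(S^5)$-like manifolds. On the geometric side, every closed simply connected $7$-manifold has positive scalar curvature \cite{GL}, and no obstruction to positive Ricci curvature is known. This leads to the following problem (compare \cite[Section 1]{Re}).

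\begin{Q}\label{Q}
Does every simply connected rational homology $7$-sphere, or even every closed simply connected $7$-manifold, admit a positive metric?
\end{Q}

Wraith \cite{Wr} answered this for homotopy $7$-spheres, and Crowley and Wraith \cite{CW} for all $2$-connected $7$-manifolds. Further examples come from connected sums and plumbings \cite{Bu,Re}, from gyrations \cite{RW}, and from Wang's work on the cohomology type of $S^2\times S^5$ (see \cite{Re2}). The surgery theorems behind these results go back to Sha and Yang \cite{SY}. They need the surgery sphere to be a small round fibre, and are iterated along trees. When $\pi_2$ has torsion, we know of published results only for individual families.

\begin{thm}\label{main}
Let $M$ be a closed simply connected $7$-manifold such that $H_2(M)$ is finite of odd order. Then $M$ admits a metric of positive Ricci curvature.
\end{thm}

\begin{cor}
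Every simply connected $\Z/2$-homology $7$-sphere admits a metric of positive Ricci curvature. This includes all $28$ oriented diffeomorphism types of $\mathcal G^3_p(S^5)$-like manifolds, for every odd prime $p$.
\end{cor}

The proof rests on the following surgery theorem. If $Q$ is a manifold with nonempty boundary, then $O(2)$ acts on $\partial(Q\times D^2)$ with orbit space $Q$.

\begin{thm}\label{surgery}
Let $Q'$ be the complement in $Q$ of an open tubular neighborhood of a neat submanifold of codimension at least $3$. If $\partial(Q\times D^2)$ admits an invariant positive metric, then so does $\partial(Q'\times D^2)$.
\end{thm}

We write $M=X_0\cup_\varphi X_1$, where $X_0$ and $X_1$ are standard pieces with positive metrics and convex boundary $N$. It is enough that $\varphi$ preserve the class of the metric on $N$. Diffeomorphisms with this property come from three sources. Loops of surgery data give handle slides. Changes of connection give Dehn twists. A passage between two commuting circle actions gives diffeomorphisms that change the class of $M$ in $\Omega_7^{Spin}(K(H_2(M),2))$. This group vanishes in the situation of \cite{Xu} but not in general, and no surgery on $3$-spheres can alter the class in it.

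\begin{rmk}
Theorem \ref{main} does not settle Problem \ref{Q}. We use the hypothesis on $G=H_2(M)$ twice: Whitehead products generate Whitehead's group $\Gamma(G)$, and the bordism group is generated by products. If $G$ is infinite or has even order, Hopf maps have to be realized as well, and we do not do this.
\end{rmk}

\begin{rmk}
Several ingredients are borrowed. Gluing along convex boundaries and the use of cores are due to Perelman \cite{Pe} and Burdick \cite{Bu}. Lemma \ref{collar} is a form of a construction of Colding and Naber \cite{CNa}. Our neck perturbs the Riemannian Schwarzschild metric, in the spirit of \cite{An,SY}, and small warpings by powers of the distance are used similarly in \cite{HNW}. Weighted surgery under stronger local hypotheses is studied in \cite{RT}. That twists of $S^3\times S^3$ preserve a class of positive metrics was shown in \cite{BNS}. The barbell maps are those of Budney and Gabai \cite{BG}, and the exchange of surgeries for Dehn twists follows Lickorish \cite{Li}.
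\end{rmk}

This paper is organized as follows. In Section \ref{S2} we state the geometric constructions. In Section \ref{S3} we define $N$, $X_0$, $X_1$ and identify diffeomorphisms that preserve the class on $N$. Theorem \ref{main} is proved in Section \ref{S4}, using the bordism computation of Section \ref{S5}. Sections \ref{S6} and \ref{S7} contain the curvature computations, including the proof of Theorem \ref{surgery}. They do not depend on Sections \ref{S3}--\ref{S5}.

\section{Circle manifolds and their metrics}\label{S2}

In this section we state three constructions: gluing, drilling and connected sum. Their results depend on choices of tubes and collars. We always identify the underlying manifolds by the evident diffeomorphisms, which are canonical up to isotopy.

A \textbf{convex piece} is a manifold with a positive metric such that $\II\geqslant0$ and the induced metric on the boundary is positive. A \textbf{core} is a convex piece with boundary a sphere, together with a path of positive metrics from its boundary metric to the round one.

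\begin{prop}\label{glue}
Two convex pieces $X_0$, $X_1$ with common boundary, together with a path of positive metrics joining the two boundary metrics, determine a class on $X_0\cup X_1$. It depends only on these data up to homotopy. If a totally geodesic hypersurface cuts a positive metric into two convex pieces, the constant path gives back its class. All this holds equivariantly for a compact group.
\end{prop}

We call $Y=\partial(Q\times D^2)$ a \textbf{circle manifold}, and its fixed set $\partial Q$ the \textbf{edge}. Invariant metrics have the form $g+u^2d\theta^2$, with $g$ a metric and $u$ a function on $Q$. A \textbf{wall} is an invariant separating hypersurface whose induced metric is positive and which is the fixed set of an equivariant isometric reflection of a neighborhood. It cuts $Y$ into two convex pieces, the \textbf{halves}.

A \textbf{system} is a sequence $K=(S_1,\dots,S_l)$, where $S_i$ is a neat submanifold of codimension at least $3$ in $Q_{i-1}$. Here $Q_0=Q$, and $Q_i$ is obtained by \textbf{drilling} $S_i$, that is, by removing an open tube around it from $Q_{i-1}$. We put $Y(K)=\partial(Q_l\times D^2)$.

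\begin{prop}\label{drill}
An invariant positive metric on $Y$ determines a class of invariant positive metrics on $Y(K)$, with the following properties.
\begin{compactenum}
\item The construction can be made continuously in compact families of metrics and systems, and equivariantly for any compact group of further symmetries. The order of disjoint members of $K$ is irrelevant. In particular, the monodromy of a loop of systems preserves the class.
\item The class of $Y(\varnothing)$ is that of $Y$.
\item Let $Z$ be a wall. Suppose that each $S_i$ misses $Z$, or is transverse to $Z$ and invariant under the reflection near $Z$. Then $Z(K\cap Z)$ is a wall in $Y(K)$, with the metric that the construction assigns to $Z$ and $K\cap Z$. Up to isotopy of convex pieces, each half of $Y(K)$ depends only on the corresponding halves of $Y$ and $K$, and Statements 1 and 2 hold for the halves.
\end{compactenum}
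\end{prop}

Let $D$ be a hemisphere of the round sphere, centered on the edge, and let $K$ be a system in $D$ that misses $\partial D$. By Statement 3 the half $D(K)$ is a core.

For connected sums we need less symmetry. Let $B\subset Y$ be a submanifold of codimension $2$, a neighborhood of which carries an $O(2)$-action as above with edge $B$. A \textbf{cone metric of angle $a\in(0,1]$} is a positive metric on $Y\setminus B$ that has the form $g+a^2u^2d\theta^2$ near $B$, where $g+u^2d\theta^2$ is smooth, invariant and positive. We also allow two commuting actions whose edges cross, with angles $a_1$, $a_2$. In that case we put $a=a_1a_2$ and let $B$ denote the intersection of the edges. On a circle manifold, an invariant positive metric gives a cone metric of every angle by rescaling $u$.

\begin{prop}\label{sum}
Given cores $C_1,\dots,C_l$ there is $a_0>0$ such that a cone metric of angle $a\leqslant a_0$ and distinct points $p_i\in B$ determine a class on $Y\#C_1\#\cdots\#C_l$. The manifold $Y$ may also be a half of a circle manifold, and the result is then a convex piece.
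\begin{compactenum}
\item The class is unchanged under isotopies of the cores and under deformations of the cone metric and the points with $a\leqslant a_0$. Hence an invariant positive metric on a circle manifold determines such a class. If the metric is invariant under two commuting actions whose edges cross at the $p_i$, both actions give the same class.
\item If a wall cuts the circle manifold $Y$ into $C$ and $C'$, and all $p_i$ lie in $C$, then
\[Y\#C_1\#\cdots\#C_l=(C\#C_1\#\cdots\#C_l)\cup C'.\]
\item If moreover $C'$ is equivariantly isotopic to a hemisphere with center $p_0$, and a further core $C_0$ is attached at $p_0$, then
\[Y\#C_0\#C_1\#\cdots\#C_l=(C\#C_1\#\cdots\#C_l)\cup C_0.\]
\end{compactenum}
\end{prop}

Here and below, equalities refer to manifolds with their classes.

Let $A=S^2\times S^4$ carry a product of round metrics. It is a circle manifold in two ways. The action $\rho_1$ rotates $S^2$ and has orbit space $S^4\times[-1,1]$. The action $\rho_2$ rotates a plane in $\R^5$ and has orbit space $S^2\times D^3$. Fix a point of $S^4$ on the edge of $\rho_2$, and let $p_\pm\in A$ be its products with the two poles of $S^2$. These points lie on the connected edge of $\rho_2$, but on different components of the edge of $\rho_1$.

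\begin{lem}\label{bigball}
For either sign, the metric of $A$ is isotopic, invariantly under $\rho_1$ and $\rho_2$, to one that contains a ball of radius greater than $\pi/2$ of the unit sphere, centered at $p_\pm$.
\end{lem}

\begin{cor}\label{switch}
Let $K_\pm$ be systems in small neighborhoods of $p_\pm$. For either action,
\[A(K_+\sqcup K_-)=A\#D(K_+)\#D(K_-),\]
and the right hand side is the same for both actions.
\end{cor}

\begin{proof}
Lemma \ref{bigball} gives decompositions $A=C_\pm\cup D$ along walls, with $D$ centered at $p_\pm$. By Proposition \ref{drill},
\[A(K_+\sqcup K_-)=C_-(K_+)\cup D(K_-),\qquad A(K_+)=C_-(K_+)\cup D(\varnothing).\]
So Proposition \ref{sum}, Statement 3, gives $A(K_+\sqcup K_-)=A(K_+)\#D(K_-)$. Now use $A(K_+)=C_+\cup D(K_+)$. By Statement 2 the last sum is $(C_+\#D(K_-))\cup D(K_+)$, and by Statement 3 this is $A\#D(K_+)\#D(K_-)$. The final assertion is Statement 1.
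\end{proof}

\section{Identify the admissible diffeomorphisms}\label{S3}

In this section we fix $G=\bigoplus_{i=1}^r\Z/k_i$ with all $k_i$ odd, define the manifolds $N$, $X_0$, $X_1$, and construct diffeomorphisms of $N$ that preserve its class.

\subsection{The two pieces and their boundary}

Consider $A$ with the action $\rho_2$. In disjoint small half-balls of its orbit space we place the following systems.
\begin{compactenum}
\item For each $i$, a system $K_i=(e_i,D_i)$. Here $e_i$ is an arc, and $D_i$ is a $2$-disc whose boundary runs $k_i$ times along the tube of $e_i$. Such a disc exists by general position.
\item Arcs $c_1,\dots,c_\ell$, where $\ell\geqslant0$.
\end{compactenum}
Let $K$ be their union and $N=A(K)$. The orbit space of $N$ is $Q=(S^2\times D^3)\natural Q_K$, where $Q_K$ is $D^5$ with $K$ drilled.

The boundary $\partial Q\subset N$ contains the sphere $z=S^2\times\mathrm{pt}$, the meridian $2$-spheres $x_i$ of the $D_i$, and the meridian $3$-spheres $a_\lambda$ of the $c_\lambda$. By Alexander duality, $Q_K$ is simply connected with $H_2=G$ generated by the $x_i$, with $H_3$ free on the $a_\lambda$, and with no higher homology. Thus $H_2(N)=\Z z\oplus G$.

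\begin{lem}\label{pieces}
With its class, $N$ is the boundary of convex pieces
\[X_0=(S^2\times D^5)\natural(Q_K\times D^2),\qquad X_1=(D^3\times S^4)\natural(Q_K\times D^2).\]
\end{lem}

\begin{proof}
$A$ is a wall in $S^2\times S^5$ and in $S^3\times S^4$. In both cases write the orbit space as a symmetric boundary connected sum with $D^5\times[-1,1]$, and drill the system $K\times[-1,1]$ in this summand. The summand becomes $Q_K\times[-1,1]$, the orbit space of the double of $Q_K\times D^2$. Apply Proposition \ref{drill}, Statement 3, and take one half.
\end{proof}

We reserve one more small half-ball, in which further arcs can be drilled. Each further arc adds a summand $S^3\times S^3$ to $N$ and a summand $S^3\times D^4$ to $X_0$ and $X_1$. An orientation-preserving diffeomorphism $\varphi$ of $N$ is \textbf{admissible} if it is the identity over the reserved half-ball and, for any number of further arcs, its extension by the identity preserves the class. Admissible diffeomorphisms form a group. For each of them,
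\[M_\varphi=X_0\cup_\varphi X_1\]
admits a positive metric by Proposition \ref{glue}. All constructions below avoid the reserved half-ball and apply for every $\ell$, so we need only check that they preserve the class.

\subsection{Dehn twists and slides}

Regard $S^3$ as the unit quaternions, and let $\alpha:(D^3,\partial D^3)\to(S^3,1)$ have degree $\pm1$. A framed $3$-sphere $S^3\times D^3\subset N$ has four \textbf{Dehn twists}, given by $(x,y)\mapsto(\alpha(y)x,y)$ and $(x,y)\mapsto(x\alpha(y),y)$. A $3$-sphere in $\partial Q$ has a canonical framing, given by its normal line in $\partial Q$ and the plane of rotation. Equivariant diffeomorphisms preserve this framing up to homotopy.

\begin{prop}\label{moves}
The following diffeomorphisms exist and are admissible. Those in Statements 2--4 are equivariant. They fix the homotopy classes in $Q$ of all the spheres $z$, $x_i$, $a_\lambda$ except as indicated.
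\begin{compactenum}
\item The four Dehn twists along each $a_\lambda$.
\item For $\lambda\neq\mu$, a diffeomorphism that takes $a_\lambda$ to the connected sum $a_\lambda\#(\pm a_\mu)$ in $\partial Q$.
\item A diffeomorphism $\sigma_i$ with $z\mapsto z\pm x_i$.
\item A diffeomorphism with $a_\lambda\mapsto a_\lambda\pm[x_i,x_j]$, where $[\ ,\ ]$ is the Whitehead product and $i=j$ is allowed.
\end{compactenum}
\end{prop}

\begin{proof}[Proof of Statement 1]
Put $c=c_\lambda$, and let $K'$ be the rest of $K$. By Lemma \ref{bigball} we may write $A=C\cup D$ along a wall, with $c$ in $D$ and $K'$ in $C$. Then $N=C(K')\cup D(c)$, and $C(K')$ is a core. Since $S^6(c)=D(\varnothing)\cup D(c)$, Proposition \ref{sum} gives
\[N=S^6(c)\#C(K').\]
In the orbit space of $S^6$, move $c$ to a diameter and drill it $O(4)$-equivariantly. The metric on $S^6(c)=S^3\times S^3$ is then a warped product $g_0+h^2g_{S^3}$. Its fibre is $a_\lambda$, and the circle acts on the base.

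Pass to a cone metric of angle $a\leqslant a_0$. Then replace $h$ by $\varepsilon h$. This leaves the Ricci curvature of the base directions unchanged and makes that of the fibre directions of order $\varepsilon^{-2}$.

A Dehn twist $T$ is a gauge transformation with values in $SO(4)$, supported over a ball that we choose disjoint from the edge. Join the trivial connection to its pullback under $T$ by a straight line. A connection changes the Ricci tensor by $O(\varepsilon)$ in an orthonormal frame. So for small $\varepsilon$ we get a path of cone metrics, constant near the edge, from our metric to its pullback under $T$. Proposition \ref{sum}, Statement 1, finishes the proof.
\end{proof}

For the other statements we use loops of systems. We need the following case of the theorem of Haefliger \cite{Ha} and its relative version \cite{Hu}:
\begin{itemize}
\item[(H)] Homotopic embedded $3$-spheres in a simply connected $7$-manifold are isotopic. Neat arcs or $2$-discs in a simply connected $5$-manifold that are homotopic rel boundary are isotopic rel boundary.
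\end{itemize}

We also recall the barbell map \cite{BG}. In a $4$-manifold take a circle with meridian sphere $x$, a disjoint $2$-sphere $\Sigma$ with trivial normal bundle, and an arc joining the circle to $\Sigma$, the \emph{bar}. Pushing a piece of the circle along the bar and spinning it around $\Sigma$ gives a loop of circles. Its monodromy on the complement is supported in a neighborhood $\mathcal B\cong(S^2\times D^2)\natural(S^2\times D^2)$ of $x$, the bar and $\Sigma$. It fixes the classes of $x$ and $\Sigma$. It adds $\pm\Sigma$ to a surface meeting $x$ once, and $\pm x$ to a surface meeting $\Sigma$ once.

A $3$-sphere that crosses the bar once and misses $x$ and $\Sigma$ changes by $\pm[x,\Sigma]$. Indeed, the change is a universal element of $\pi_3(\mathcal B)$, and this group injects into $\pi_3\big((S^2\times S^2)\#(S^2\times S^2)\big)$. There the connected sum sphere has class $\pm[x,x^*]$, where $x^*$ is dual to $x$, and its image has class $\pm[x,x^*\pm\Sigma]$.

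\begin{proof}[Proof of Proposition \ref{moves}, Statements 2--4]
For Statement 2, drill $c_\mu$ last. Move one of its ends around a loop in the boundary that crosses $a_\lambda$ once and misses the other spheres. By (H) this closes up to a loop of arcs. On $\partial Q$ the monodromy is a slide of one $1$-handle over another, which takes $a_\lambda$ to $a_\lambda\#(\pm a_\mu)$.

Next drill $D_i$ last, and let $Q^-$ be the orbit space just before this step. Spin $\partial D_i$ around a sequence of spheres $\Sigma$ in $\partial Q^-$, dragging $D_i$ along. The homotopy class of $D_i$ rel boundary changes by the signed sum of the classes of these spheres in $\pi_2(Q^-)$. If that sum vanishes, (H) closes up the motion to a loop of systems. On $\partial Q$ its monodromy is the composite of the barbell maps.

For Statement 3, take $\Sigma=\mathrm{pt}\times\partial D^3$. It bounds in $Q^-$ and meets $z$ once. Choose the bar disjoint from all $a_\lambda$.

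For Statement 4, spin around a parallel copy of $z$ along a bar that crosses $a_\lambda$ once and misses the other $a_\mu$. Then spin in the opposite sense along a bar that misses all $a_\mu$. The effect is $a_\lambda\mapsto a_\lambda\pm[x_i,z]$. Conjugating by $\sigma_j$ gives $a_\lambda\mapsto a_\lambda\pm[x_i,z\pm x_j]$. The quotient of these two maps is the required one.
\end{proof}

\subsection{Diffeomorphisms that change the bordism class}

For $\gamma\in G$ let $f_\gamma:N\to K(G,2)$ be the map that is the identity on $G\subset H_2(N)$ and sends $z$ to $\gamma$. Call an admissible diffeomorphism $\beta$ \textbf{neutral} if it acts trivially on $H_2(N)$. Since $H^1(N;G)=0$, the map $f_\gamma$ then extends to the mapping torus $N_\beta$, uniquely up to homotopy. This gives a class $[N_\beta,f_\gamma]\in H_7(K(G,2))$.

For $i<j$ put $d_{ij}=\gcd(k_i,k_j)$, and let
\[H_{ij}=H_5\big(K(\Z/k_i\oplus\Z/k_j,2)\big)\subset H_5(K(G,2)).\]
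By Lemma \ref{homology}, $H_{ij}$ is cyclic of order dividing $d_{ij}$. A dot denotes the Pontryagin product.

\begin{prop}\label{tor}
For $i<j$ and $\gamma\in G$ there are a neutral $\beta$ and a generator $v$ of $H_{ij}$ such that $[N_\beta,f_0]=\gamma\cdot v$.
\end{prop}

\begin{proof}
Conjugating by a product of the $\sigma_l$ exchanges $f_0$ and $f_\gamma$. So it suffices to find a neutral $\beta$ with $[N_\beta,f_\gamma]=\pm\gamma\cdot v$.

Move $K_i$ along the edge of $\rho_2$ to $p_+$, and move the rest of $K$ to $p_-$. By Corollary \ref{switch}, $N$ with its class is also the result of drilling these systems for the action $\rho_1$. This identification respects the connected summands, so it preserves $z$ and the $x_l$ up to sign. The new orbit space $P$ is $S^4\times[-1,1]$ with $K_i$ drilled at the top and the rest of $K$ drilled at the bottom. It has two boundary components, and $H_2(P)=G$.

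\emph{The loop.} Put $d=d_{ij}$. Keeping its ends fixed, spin $e_j$ around the sphere $x_i$ a total of $k_i/d$ times, and drag $D_j$ along. The boundary of the resulting disc is homotopic to $\partial D_j$ in the bottom boundary $4$-manifold, hence isotopic to it. As $\partial D_j$ runs $k_j$ times along $e_j$, the two discs then differ by
\[\pm k_j(k_i/d)\,x_i=0\]
in $\pi_2$. By (H) we obtain a loop of systems. Let $\beta$ be its monodromy. It preserves the meridians $x_l$. It also preserves $z$, which lies over an arc joining the two boundary components of the simply connected manifold $P$. So $\beta$ is neutral.

\emph{The mapping torus.} $N_\beta$ is a circle manifold whose orbit space $\widetilde P$ is the mapping torus of $P$. Write $\partial\widetilde P=V_+\sqcup V_-$. Choose $t:\widetilde P\to[-1,1]$ equal to $\pm1$ exactly on $V_\pm$. Then
\[N_\beta\cong\{(q,y)\in\widetilde P\times S^2: y_3=t(q)\}.\]
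The map $f_\gamma$ is the restriction of the sum of the natural map $\widetilde P\to K(G,2)$ and the map $S^2\to K(G,2)$ of class $\pm\gamma$. The region $\{y_3\geqslant t(q)\}$ is an $8$-chain whose boundary consists of $N_\beta$ and $V_-\times S^2$. Hence
\[[N_\beta,f_\gamma]=\pm\gamma\cdot[V_-]=\mp\gamma\cdot[V_+].\]

\emph{The class of $V_+$.} Let $\xi_l\in H^2(\widetilde P;\Z/k_l)$ be dual to $x_l$, and let $\delta$ be the integral Bockstein. The class $\xi_l$ is given by linking with the trace of $D_l$ in $S^1\times S^4\times[-1,1]$, which is a relative cycle mod $k_l$. For $l\neq i,j$ it vanishes on $V_+$, so $[V_+]\in H_{ij}$.

The boundary of the trace of $D_j$ is $k_j$ times the trace of $e_j$. So $\pm\delta\xi_j$ is given by linking with the trace of $e_j$. This class extends over the neighborhood of $S^1\times K_i$ that $V_+$ cuts off. In that neighborhood, the coboundary of $\xi_i|_{V_+}$ is dual to $S^1\times D_i$. Therefore $\langle\xi_i\,\delta\xi_j,[V_+]\rangle$ is, up to sign, the linking number mod $k_i$ of the trace of $e_j$ with $S^1\times D_i$. By construction this is $k_i/d$, which has order $d$ in $\Z/k_i$. Thus $[V_+]$ generates $H_{ij}$.
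\end{proof}

\section{Construct the $7$-manifolds}\label{S4}

In this section we prove Theorem \ref{main}. Let $\mathcal M$ be the set of manifolds $M_\varphi$ with $\varphi$ neutral and $\ell$ arbitrary. They all admit positive metrics. We show that $\mathcal M$ is closed under surgery on $3$-spheres and meets every bordism class.

\begin{lem}\label{pi3}
For neutral $\varphi$, the manifold $M_\varphi$ is simply connected with $H_2(M_\varphi)=G$. The group $\pi_3(M_\varphi)$ is generated by the images of the classes $a_\lambda$ and $[x_i,x_j]$ of $\pi_3(X_0)$.
\end{lem}

\begin{proof}
The map $H_2(N)\to H_2(X_0)$ is an isomorphism, and $H_2(N)\to H_2(X_1)=G$ is the quotient by $z$. The map $H_3(N)\to H_3(X_1)$ is onto. By the Mayer--Vietoris sequence, $H_2(M_\varphi)=G$ and $H_3(X_0)\to H_3(M_\varphi)$ is onto. So the $a_\lambda$ generate $H_3(M_\varphi)$.

Now use Whitehead's exact sequence $\Gamma(G)\to\pi_3(M_\varphi)\to H_3(M_\varphi)\to0$. The group $\Gamma(G)$ has odd order and is generated by the classes $x\circ\eta$. Since $2(x\circ\eta)=\pm[x,x]$, it is generated by Whitehead products.
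\end{proof}

Let $L,R\in\pi_3(SO(4))$ be given by left and right multiplication of quaternions. They generate this group.

\begin{lem}\label{twist}
Let $s\subset N$ be a framed $3$-sphere, pushed into the collar of $X_0$. Composing $\varphi$ with the four Dehn twists along $s$ changes $M_\varphi$ by surgery on $s$, with the framing changed by the four elements $L^{\pm1}$, $R^{\pm1}$.
\end{lem}

\begin{proof}
Composing with a twist amounts to removing a tube $S^3\times D^4$ around $s$ and regluing it by one of the maps $(x,y)\mapsto(y^{\pm1}x,y)$, $(x,y)\mapsto(xy^{\pm1},y)$ of $S^3\times S^3$. Take the first map, $(yx,y)$. The substitution $(u,c)=(yx,x^{-1})$ extends to a diffeomorphism $S^3\times D^4\to D^4\times S^3$, and it turns the gluing map into $(u,c)\mapsto(u,uc)$. This is surgery with framing $L$. In the same way the other three maps become $(u,cu^{-1})$, $(u,cu)$ and $(u,u^{-1}c)$.
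\end{proof}

\begin{prop}\label{closed}
$\mathcal M$ is closed under surgery on framed embedded $3$-spheres.
\end{prop}

\begin{proof}
Let $\kappa\subset M=M_\varphi$ be a framed $3$-sphere. By Lemma \ref{pi3} its homotopy class is the image of a combination $\omega\in\pi_3(Q)$ of the $a_\lambda$ and the $[x_i,x_j]$.

Drill $l+1$ further arcs, with meridians $b_0,\dots,b_l$. This replaces $M$ by its connected sum with $l+1$ copies of $S^3\times S^4$. Pushed into $X_0$, the $b_\mu$ become the spheres $S^3\times\mathrm{pt}$ with their product framings.

By Proposition \ref{moves} there is an admissible equivariant $\psi$ such that $s_0=\psi(b_0)$ has class $b_0+\omega$. We choose $\psi$ supported away from the last $l$ arcs and independent of $l$. By Statement 2 of the same proposition, the framed sphere
\[s=s_0\#b_1\#\cdots\#b_l\]
is also the image of $b_0$ under an admissible diffeomorphism. So the Dehn twists along $s$ and along the $b_\mu$ are admissible. They are neutral, since they are supported in copies of $S^3\times D^3$.

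Compose $\varphi$ with one twist along $s$ and one along each $b_\mu$, the latter on the side of $X_0$. By Lemma \ref{twist}, the resulting member of $\mathcal M$ is obtained by surgeries on the $b_\mu$, pushed deep into $X_0$, and on $s$. The framings are changed by arbitrary elements $\theta_\mu$ and $\theta$ of $\{L^{\pm1},R^{\pm1}\}$.

The surgery on $b_\mu$ turns its summand $S^3\times S^4$ into $S^7$. To identify it with the standard sphere, extend $\theta_\mu$ over the exterior $S^3\times D^4$ of $b_\mu$. This shows that the parallel copy of $b_\mu$ in $N$ becomes an unknot whose framing differs from the trivial one by $\theta_\mu^{-1}$. So these surgeries restore $M$. In $M$ the sphere $s_0$ is homotopic to $\kappa$, hence isotopic to it by (H). The sphere $s$ is $s_0$ with its framing changed by $\theta_1^{-1}\cdots\theta_l^{-1}$.

Fix $\theta_0$ and $\theta$. As $l$ and $\theta_1,\dots,\theta_l$ vary, this product takes every value in $\pi_3(SO(4))$. For a suitable choice, the surgery on $s$ is the given surgery on $\kappa$.
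\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M$ be as in the theorem, and identify $H_2(M)$ with $G$. Since $H^2(M;\Z/2)=0$, the manifold $M$ is spin, and so is every member of $\mathcal M$. Each of them has a map to $K(G,2)$ that induces the identity on $G$.

For neutral $\varphi$ and $\beta$ there is the usual bordism from $M_\varphi\sqcup N_\beta$ to $M_{\varphi\beta}$. The maps to $K(G,2)$ extend over it, because they restrict to $f_0$ on $N$ and $H^1(N;G)=0$. So
\[[M_{\varphi\beta}]=[M_\varphi]\pm[N_\beta,f_0]\in H_7(K(G,2)).\]
By Proposition \ref{bordism}, $[M]-[M_{\mathrm{id}}]$ is a sum of products $\gamma\cdot v$ with $v$ in some $H_{ij}$. By Proposition \ref{tor} there is $M'\in\mathcal M$ with $[M']=[M]$. By Proposition \ref{bordism} again, there is a spin bordism $W$ over $K(G,2)$ from $M'$ to $M$.

After surgery below the middle dimension \cite{Kr} we may assume $\pi_1(W)=0$, $\pi_2(W)=G$ and $\pi_3(W)=0$. Then $(W,M')$ and $(W,M)$ are $3$-connected. By duality $H_*(W,M')$ is free and concentrated in degree $4$. By Smale's theorem \cite{Sm}, $W$ is obtained from $M'\times[0,1]$ by attaching $4$-handles. So $M$ arises from $M'$ by surgeries on $3$-spheres. By Proposition \ref{closed}, $M$ belongs to $\mathcal M$ and admits a positive metric.
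\end{proof}

\section{Compute the bordism group}\label{S5}

In this section all homology groups have coefficients in $\Z[1/2]$. This loses nothing for $K(G,2)$, whose reduced homology is odd torsion.

Write $G=F/E$, where $F$ has basis $y_1,\dots,y_r$, and $E$ has basis $r_1,\dots,r_r$ with $r_i\mapsto k_iy_i$. Consider the homology Serre spectral sequence of
\[K(F,2)\to K(G,2)\to K(E,3).\]
It is multiplicative for the Pontryagin product. The homology of the fibre is the divided power algebra on the $y_i$. Up to degree $7$, the reduced homology of the base consists of $E$ in degree $3$, $\Lambda^2E$ in degree $6$, and $E/3E$ in degree $7$. The last group is detected by the mod $3$ Steenrod powers $P^1$ of the fundamental classes. The differential $d^3$ is the derivation with $d^3r_i=k_iy_i$.

\begin{lem}\label{homology}
$H_3(K(G,2))=0$. The group $H_5(K(G,2))$ is generated by the classes
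\[v_{ij}=\frac{k_j}{d_{ij}}\,r_iy_j-\frac{k_i}{d_{ij}}\,r_jy_i,\qquad i<j.\]
The class $v_{ij}$ generates $H_{ij}$, and $d_{ij}v_{ij}=0$.
\end{lem}

\begin{proof}
The differential is injective on $E^3_{3,0}$. In total degree $5$ only $E^3_{3,2}$ is nonzero, and its cycles are spanned by the $v_{ij}$. Finally, $d_{ij}v_{ij}=\pm d^3(r_ir_j)$.
\end{proof}

\begin{prop}\label{bordism}
The map $\Omega_7^{Spin}(K(G,2))\to H_7(K(G,2))$ is injective. Its image lies in the subgroup generated by the products $\gamma\cdot v_{ij}$ with $\gamma\in G$.
\end{prop}

\begin{proof}
We have $\Omega_7^{Spin}=0$ and $H_3(K(G,2))=0$, and $K(G,2)$ is mod $2$ acyclic. So $H_7(K(G,2))$ is the only term of total degree $7$ in the Atiyah--Hirzebruch spectral sequence. This gives injectivity.

Let $M\to K(G,2)$ be a closed oriented $7$-manifold. The fundamental classes of $K(E,3)$ pull back to torsion classes $y\in H^3(M)$. By Wu's formula,
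\[\langle P^1y,[M]\rangle\equiv\pm\langle p_1(M)\,y,[M]\rangle=0\pmod 3.\]
So $[M]$ maps to zero in $H_7(K(E,3))$, and therefore lies in $E^\infty_{3,4}$. It is represented by a cycle $\sum r_iP_i$, where the $P_i$ are quadratic polynomials in the $y_l$ with $\sum k_iy_iP_i=0$.

Split this equation according to cubic monomials. For each monomial it has the form $\sum k_it_i=0$, the sum being over those $i$ for which $y_i$ divides the monomial. The solutions of such an equation are generated by those with only two nonzero entries, as one checks after localizing at each prime. These give multiples of the cycles $y_l\,v_{ij}$.
\end{proof}

\section{Glue metrics and form connected sums}\label{S6}

In this section we prove Propositions \ref{glue} and \ref{sum}. We use Perelman's gluing theorem \cite{Pe} in the family version of \cite{BWW}:
\begin{quote}
If two positive metrics agree on a common boundary and the sum of the second fundamental forms is positive definite, then their union can be smoothed to a positive metric in an arbitrarily thin neighborhood of the seam, continuously in compact families.
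\end{quote}
The smoothing interpolates in the normal variable and respects isometries. A semidefinite sum is made definite by a small conformal change that is trivial on the boundary. So the class of the result is well defined.

The next lemma is a special case of local flexibility \cite{BH}.

\begin{lem}\label{local}
Let $g_0$ and $g_1$ be positive near a closed submanifold, with the same $1$-jet along it. Then $g_0$ can be isotoped, within a small neighborhood, to agree with $g_1$ near the submanifold.
\end{lem}

\begin{proof}
Let $t$ be the distance to the submanifold. Take a cutoff $\chi(t)$, equal to $1$ near $0$, with $|t\chi'|,|t^2\chi''|\leqslant\delta$ and support in $[0,\delta]$. Since $g_1-g_0=O(t^2)$, the Ricci tensor of $g_0+\lambda\chi(g_1-g_0)$, $0\leqslant\lambda\leqslant1$, is a convex combination of those of $g_0$ and $g_1$ up to $O(\delta)$.
\end{proof}

Let $X$ have dimension $m+1$. Call it a \textbf{plug} if it has a positive metric whose boundary metric $h$ satisfies $\Ric_h>(m-1)h$ and $\II>h$.

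\begin{lem}\label{collar}
Let $X$ be a plug with boundary metric $h_0$. Let $h_t$, $0\leqslant t\leqslant1$, be a path of metrics with $\Ric_{h_t}>(m-1)h_t$ and nonincreasing total volume. After attaching a collar and rescaling, $X$ becomes a plug with boundary metric $h_1$. The collar is foliated by convex hypersurfaces homothetic to the $h_t$. The construction works in compact families and equivariantly.
\end{lem}

\begin{proof}
Choose $\lambda>1$ with $\II>\lambda h_0$ and $\Ric_{h_t}>(m-1)\lambda^2h_t$. By Moser's theorem we may assume that the volume forms of the $h_t$ are constant multiples of each other. Put $k_t=\lambda^{2-t}h_t$. For large $T$ consider
\[d\rho^2+\rho^2k_{(\log\rho)/T},\qquad 1\leqslant\rho\leqslant e^T.\]
Let $v$ be the logarithm of the volume density of $k$, and let dots denote derivatives with respect to $\log\rho$. Then $\dot v\leqslant-c/T$ for some $c>0$, and
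\[\rho^2\,\Ric(\partial_\rho,\partial_\rho)=-\dot v-\ddot v-\tfrac14|\dot k|^2\geqslant c/T-O(T^{-2}).\]
In an orthonormal frame, the tangential block of $\rho^2\Ric$ is bounded below by a positive constant, and the mixed terms are $O(1/T)$. So the metric is positive.

The slices have principal curvatures $(1+O(1/T))/\rho$. If the slice at time $t$ is rescaled to $h_t$, these become $\lambda^{1-t/2}+O(1/T)$. So Perelman's theorem applies at $t=0$, and $\II>h_1$ at $t=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{glue}]
Make $X_0$ strictly convex and scale it down until it is a plug. Multiply the given path by a small and rapidly decreasing factor, so that Lemma \ref{collar} applies. The new boundary is homothetic to $\partial X_1$, so we can rescale and glue. The choices range over connected sets, and the same construction for a homotopy of the data gives an isotopy. For a constant path, all slices of the collar are homothetic to $\partial X_1$, and we may shrink the collar to nothing.
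\end{proof}

\emph{Smoothing a cone metric.} Given $a\in(0,1]$ and $\delta>0$, put $\chi(x)=x\,e^{-\omega(\log x)}$. Here $\omega=0$ near $-\infty$, $\omega=-\log a$ for $x\geqslant\delta$, and
\[0\leqslant\omega'\leqslant\delta,\qquad \omega''+\omega'-(\omega')^2+\delta x^2\geqslant0.\]
To find such a function, let $\omega'$ rise to a small constant, stay there for a long time, decay like $x^{-1/2}$, and be cut off once it is negligible. The admissible $\omega$ form a convex set, and $t\omega$ is admissible for the angle $a^t$ when $0\leqslant t\leqslant1$. The conditions say that
\[\lambda:=x\chi'/\chi\in[1-\delta,1],\qquad \chi''\leqslant\delta\chi.\]

The Ricci tensor of $g+u^2d\theta^2$ is $\Ric_g-\Hess u/u$ on the orbit space and $-\Delta u/u$ on the circles. Near the edge, replace $au$ by $\chi(u)$. This gives a smooth metric, and
\[\frac{\Hess\chi(u)}{\chi(u)}=\lambda\,\frac{\Hess u}{u}+\frac{\chi''}{\chi}\,du^2.\]
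Since $\Hess u/u$ is bounded, the lower Ricci bound drops by $O(\delta)$ only. The same holds on invariant hypersurfaces orthogonal to the edge. Their principal curvature in the circle direction is multiplied by $\lambda$, and the others do not change. Two crossing edges are smoothed one after the other, and the estimate remains uniform.

\begin{proof}[Proof of Proposition \ref{sum}]
Let $\dim Y=m+1$. By Lemma \ref{collar} there is $c\in(0,1)$ such that each $C_i$, with a collar attached and rescaled, is a plug with boundary $c^2g_{S^m}$. Put $a_0=c^m/2$.

By Lemma \ref{local}, applied equivariantly, we may assume that the smooth model of the cone metric has constant curvature $1$ on a small ball of radius $r$ about $p_i$. Smooth the edges with $\delta\ll r$, remove the ball, and multiply lengths by $\cot r$. The new boundary has metric $\cos^2r\cdot h_a$, where $h_a$ is the smoothing of the unit sphere with the given cone angles. All its principal curvatures are at least $-1$.

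Smoothing with $t\omega$ in place of $\omega$ gives metrics $h_{a^t}$. Consider the path
\[\big(c^{1-t}\cos^tr\big)^2\,h_{a^t},\qquad 0\leqslant t\leqslant1.\]
As $\delta\to0$, the lower Ricci bound of $h_{a^t}$ is at least $m-1-o(1)$. The logarithmic derivative of the volume along the path tends to $\log(a\cos^mr/c^m)$, which is negative. So for small $\delta$, Lemma \ref{collar} turns $C_i$ into a plug with boundary $\cos^2r\cdot h_a$, and Perelman's theorem glues it in.

The construction works in compact families. The oriented frame at $p_i$ does not matter: changing it rotates the round boundary of $C_i$, and $SO(m+1)$ is connected. For two actions, deform the angles from $(a,1)$ to $(1,a)$, keeping their product fixed. This proves Statement 1.

Rescaling and smoothing the circles keeps a wall totally geodesic and positive. Letting $a\to1$ on $C'$ is an isotopy of convex pieces, which proves Statement 2.

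For Statement 3 we may assume by Proposition \ref{glue} that $C'$ is a hemisphere. After $C_0$ has been inserted, slide its boundary inward through the convex spheres about $p_0$, and then through the slices of the collar. This is an isotopy of convex pieces ending at $C_0$. Along it the boundary runs, up to scale and homotopy, through the path $h_{a^t}$, which is also the path used in Statement 2.
\end{proof}

\section{The drilling construction}\label{S7}

In this section we prove Proposition \ref{drill}, and hence Theorem \ref{surgery}, and then Lemma \ref{bigball}. We first move the edge out of the way. A \textbf{weighted structure} on $Q$ is a metric $g$ with strictly convex boundary and a function $u$, positive up to the boundary, such that
\begin{equation}\label{W}
u\,\Ric_g-\Hess u>0,\qquad \Delta u<0.
\end{equation}
These inequalities say that $g+u^2d\theta^2$ is positive on $Q\times S^1$. They are unchanged when $u$ is multiplied by a positive constant.

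\subsection{Cap and cut}

\begin{lem}\label{cap}
A weighted structure on $Q$ determines a class of invariant positive metrics on $\partial(Q\times D^2)$. Every such class arises from a weighted structure.
\end{lem}

\begin{proof}
\emph{Capping.} Near $\partial Q$ write $g=dt^2+g_t$, where $t$ is the distance to the boundary. Put $w=\sin(Ct)/C$. Then
\[-\Hess w/w=C^2dt^2+(w'/w)\,\II_t,\]
so for large $C$ the function $w$ satisfies \eqref{W} on a thin collar.

Let $\Theta$ be a smoothing of the minimum of two positive numbers that is concave, nondecreasing and homogeneous of degree one. We take it equal to the minimum unless their ratio lies in $[1/2,2]$. For small $\varepsilon$, the function $\tilde u=\Theta(\varepsilon u,w)$ equals $w$ near the boundary and extends by $\varepsilon u$ beyond the collar. It satisfies \eqref{W} in the interior, because
\[\tilde u=\Theta_1\,\varepsilon u+\Theta_2\,w,\qquad \Hess\tilde u\leqslant\Theta_1\,\varepsilon\Hess u+\Theta_2\,\Hess w.\]

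Finally replace $g_t$ by $g_{\tau(t)}$, where $\tau(t)=\delta\tau_0(t/\delta)$ and $\delta$ is small. The function $\tau_0$ is even, equals $t$ for $t\geqslant1$, and has $\tau_0''>0$ on $[0,1)$. The metric $dt^2+g_{\tau(t)}+w^2d\theta^2$ is smooth at the edge. For $t\leqslant\delta$ its Ricci tensor is as follows.
\begin{compactitem}
\item Along $\partial Q$ it is $(\tau''+\tau'w'/w)\II+O(1)$, which is at least a positive multiple of $1/\delta$.
\item In the direction $\partial_t$ and along the circles it is at least $C^2-O(1)$.
\item The mixed terms are $O(1)$.
\end{compactitem}
The $O(1)$ terms do not depend on $C$ or $\delta$, so the metric is positive.

\emph{Cutting.} Given an invariant positive metric with edge $B$, Lemma \ref{local} lets us assume that it has the form
\[dt^2+b^2g_B+w^2d\theta^2,\qquad b=1-\Lambda t^2,\quad w=\sin t,\]
for $t\leqslant t_0$. Here $\Lambda$ is large and then $t_0$ is small. Removing $\{t<t_1\}$, for some $t_1<t_0$, leaves a weighted structure.

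We check that capping it gives back the original class. Consider profiles $(b,w)$ on $[t_*,t_0]$ that close up smoothly at $t_*$, equal $(1-\Lambda t^2,\varepsilon\sin t)$ near $t_0$, and satisfy
\[w''/w<0,\quad w'\geqslant0,\quad \tfrac12\leqslant b\leqslant1,\quad -1\leqslant b'\leqslant0,\quad b''<-\Lambda/4.\]
For large $\Lambda$ they all give positive metrics, if we use the weight $\varepsilon u$ outside. For fixed $(t_*,\varepsilon)$ they form a convex set. It is nonempty for $t_*=0$ and $\varepsilon\leqslant1$, and also for $0\leqslant t_*\leqslant t_1$ and small $\varepsilon$. The original metric has such a profile with $(t_*,\varepsilon)=(0,1)$, and the capped metric has one with $t_*=t_1$. So the two are isotopic.
\end{proof}

\subsection{Drill a weighted structure}

\begin{lem}\label{neck}
Let $(g,u)$ be a weighted structure on $Q$, and let $S\subset Q$ be a neat submanifold of dimension $j$ and codimension $m+1\geqslant3$. Then the complement of a tube around $S$ has a weighted structure that equals $(g,u)$ outside any prescribed neighborhood of $S$.
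\end{lem}

\begin{proof}
Isotope $S$ to meet $\partial Q$ orthogonally. Choose a tubular neighborhood, compatible with $\partial Q$, whose derivative along $S$ is the identity of the normal bundle $\nu$. Given positive functions $h$, $b$, $U$ of one variable $s$, put $\rho=h/b$. Define $\Phi(s,\xi)=\rho(s)\xi$ for unit vectors $\xi\in\nu$, and
\begin{equation}\label{ansatz}
\hat g=b^2\,\Phi^*g+\big(1-b^2\rho'^2\big)\,ds^2,\qquad \hat u=U\,\Phi^*u.
\end{equation}
The function $\rho$ need not be monotone. For $(h,b,U)=(s,1,1)$ we recover $(g,u)$.

If $g$ is flat, $S$ is affine and $u=1$, then $\hat g+\hat u^2d\theta^2$ is the \emph{model metric}
\[ds^2+h^2g_{S^m}+b^2g_{\R^j}+U^2d\theta^2.\]
With $V=h^mb^jU$, its Ricci eigenvalues are
\begin{align*}
R_1&=-m\frac{h''}{h}-j\frac{b''}{b}-\frac{U''}{U},&
R_2&=(m-1)\frac{1-h'^2}{h^2}-\frac{h''}{h}-\frac{h'}{h}\Big(j\frac{b'}{b}+\frac{U'}{U}\Big),\\
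R_3&=-\frac1V\Big(V\frac{b'}{b}\Big)',&
R_4&=-\frac1V\Big(V\frac{U'}{U}\Big)'.
\end{align*}
In general, take the part of the tube at distance about $s$ from a point of $S$, rescale it to unit size, and normalize $u$. It is then $O(s)$-close to the flat case in every $C^k$-norm. We shall arrange that the curvature of the model outweighs this error.

\emph{Step 1: the outer region.} Fix $\kappa\geqslant j+1$. For $s\leqslant s_1$ put
\begin{equation}\label{outer}
h=(1-\eta)s-\eta\kappa s^{3/2},\qquad b=U=1-\eta s^{1/2}.
\end{equation}
On $[s_1,2s_1]$ replace $\eta$ by $\eta$ times a cutoff function. For small $s_1$ and $\eta$, and $s\leqslant s_1$, we have
\[R_1\geqslant\eta s^{-3/2}\big(\tfrac34m\kappa-\tfrac{j+1}2\big),\qquad
R_3,R_4=\eta s^{-3/2}\big(\tfrac m2-\tfrac14+O(\eta)\big),\qquad R_2\geqslant\eta s^{-2}.\]

In rescaled coordinates, the change of the Ricci tensor is a smooth function of $\eta$ and of the data $(g,u)$, and it vanishes for $\eta=0$. So it differs from the change in the flat case by $O(\eta s)$, which is $O(\eta/s)$ before rescaling. Choose $s_1$ so small that this is less than half of the $R_i$. Then choose $\eta$ so small that \eqref{W} also persists on $[s_1,2s_1]$. Now \eqref{W} holds for all $s>0$.

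In the flat case $\partial Q$ is totally geodesic for every profile. So the same argument shows that its second fundamental form changes by $O(\eta)$, uniformly in $s$. For small $\eta$ it stays strictly convex. We now fix $\eta$.

\emph{Step 2: a neck.} We construct functions $(H,U_0)$ on $[s_0,\infty)$ with the following properties.
\begin{compactitem}
\item They equal $((1-\eta)s,1)$ for $s\geqslant1$, and $H'(s_0)<0$.
\item The profile $(H,1,U_0)$ has $R_1,R_2,R_4>0$ for $s<1$.
\end{compactitem}
Choose $1-\eta<w_1<\beta<1$. Choose $0<\alpha<\alpha'$ so small that $\gamma=\beta+2m\alpha'/(m-1)$ satisfies $\beta\gamma<1$ and $1-\beta\gamma>(\gamma-\beta)\alpha$. Solve
\[H'=w,\qquad Hw'=\tfrac{m-1}2(\beta-w)(w+\gamma),\qquad U_0=w+\alpha\]
on the interval where $-\alpha/2\leqslant w\leqslant w_1$. Then $w'>0$ and $w''=-m(w+\alpha')w'/H$. Hence
\[R_1=\frac{m(\alpha'-\alpha)w'}{HU_0}>0,\qquad R_4=\frac{m\alpha'w'}{HU_0}>0.\]
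Since $w/U_0<1$, we also have
\[H^2R_2>(m-1)(1-w^2)-2Hw'=(m-1)\big(1-\beta\gamma+(\gamma-\beta)w\big)>0.\]

Just to the left of $s=1$, take instead
\[H=(1-\eta)s-e^{-1/(1-s)},\qquad U_0=1-e^{-1/(1-s)}.\]
Here too $R_1,R_2,R_4>0$. Rescale and translate the first solution so that its end $w=w_1$ meets the second at a point close to $1$. At that point both $H'$ and $U_0'$ jump downward. The second derivatives enter $R_1$, $R_2$, $R_4$ with nonpositive coefficients, so the corner can be smoothed with the strict inequalities preserved.

\emph{Step 3: insert the neck at a small scale $\varrho$.} Extend $s^{3/2}$ from a neighborhood of $[1,\infty)$ to a smooth function $h_1$ on $[s_0,\infty)$. Extend $s^{1/2}$ likewise to a function $b_1$ with
\[b_1'>0,\qquad (H^mU_0\,b_1')'>0.\]
With lengths measured in units of $\varrho$, put
\[h=H-\eta\kappa\varrho^{1/2}h_1,\qquad b=1-\eta\varrho^{1/2}b_1,\qquad U=U_0\,b.\]
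For $s\geqslant1$ this is \eqref{outer}. We claim that on $[s_0,3]$ all four eigenvalues are at least $c\varrho^{1/2}$, for some $c>0$ and all small $\varrho$.
\begin{compactitem}
\item For $R_3$ this follows from the choice of $b_1$.
\item For the others, away from a neighborhood of $[1,3]$, it follows from Step 2.
\item Near $[1,3]$ the terms of order zero in $\varrho$ are nonnegative. Those of order $\varrho^{1/2}$ are positive, by Step 1 and continuity.
\end{compactitem}
The data differ from flat ones by $O(\varrho)$. So for small $\varrho$, \eqref{ansatz} is a metric satisfying \eqref{W}. At $s=s_0$ we have $h'\leqslant-c$ and $b'\leqslant-c\varrho^{1/2}$. So the new boundary face $\{s=s_0\}$ is strictly convex as well.

\emph{Step 4: the old boundary.} In the same units, the second fundamental form of $\partial Q$ is $O(\varrho)$ on $[s_0,3]$. It is positive for $s\geqslant1$ by Step 1. Choose a fixed function $\zeta$ that is supported in $\{s<3\}$ and vanishes on $\partial Q$. Its outward normal derivative should be nonnegative, and positive for $s\leqslant2$.

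Multiply $\hat g$ by $e^{2\lambda\varrho\zeta}$. For a large constant $\lambda$, independent of $\varrho$, the old face becomes strictly convex. This perturbation has size $O(\lambda\varrho)\ll\varrho^{1/2}$, so it preserves the inequalities of Step 3.

The two faces meet at an angle close to $\pi/2$. A smoothed maximum of strictly convex defining functions rounds the corner to a strictly convex boundary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{drill}]
Cut the metric on $Y$ as in Lemma \ref{cap}. Apply Lemma \ref{neck} to $S_1,\dots,S_l$ in turn, and cap. Statement 2 is the last part of the proof of Lemma \ref{cap}.

The choices are tubular neighborhoods, cutoff functions, profiles, and constants that need only be small or large enough, in the order stated. Each choice ranges over a connected set, and the later constants can be taken uniformly over a compact set of earlier choices and data. So the construction can be made in compact families, and the class is independent of the choices. If the tubes and cutoffs are invariant under a compact group, so is the result. Lemma \ref{neck} is local, so disjoint submanifolds can be drilled in either order. This proves Statement 1.

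For Statement 3, make all choices symmetric near $Z$. The wall is totally geodesic and orthogonal to the edge and to each $S_i$ that it meets. So every formula above restricts on $Z$ to the same formula for $Z$ and $K\cap Z$. The codimension $m+1$ is the same there, and the same $\kappa$ and the same neck serve for both. Choose the constants to suit both $Y$ and $Z$. Then $Z(K\cap Z)$ is a wall with the asserted metric, and this remains true along all the isotopies above. Each operation is local once the constants are fixed, which gives the assertion about halves.
\end{proof}

\begin{proof}[Proof of Lemma \ref{bigball}]
Drill the center $q$ of the orbit space $D^5$ of the round $S^6$. This gives $S^6(q)=S^2\times S^4$ with the action $\rho_1$ and an $O(2)\times O(5)$-invariant positive metric.

Now move $q$ along a diameter, keeping $O(2)\times O(4)$-symmetry, until a hemisphere misses it. By Proposition \ref{drill} the metric is then the union of a convex piece and a hemisphere. Make that piece strictly convex with round boundary by Lemma \ref{collar}. Perelman's theorem then lets us replace the hemisphere by a slightly larger ball. Its center is one of $p_\pm$, and a reflection of $S^2$ gives the other. It remains to join the $O(2)\times O(5)$-invariant metric to the product through metrics with the same symmetry.

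Such a metric can be written as
\[\frac{dy^2}{\phi}+\phi\,d\theta^2+h^2g_{S^4},\qquad y\in I,\]
where $h>0$, and $\phi$ is positive inside the interval $I$ and vanishes at its ends with slopes $\pm2$. Scaling $h$ down preserves positivity and makes the $S^4$-directions positive. So along a compact path only the other two eigenvalues matter. They are positive exactly when
\[\mathcal L\phi:=-(h^4\phi')'-8h^3\max(h'',0)\,\phi>0.\]
For given $h$ and $I$, the admissible $\phi$ form a convex set.

This set is nonempty for every subinterval of $I$. Indeed, the given $\phi$ is a strict supersolution there, so the maximum principle holds. Hence $\mathcal L\phi=f$ has a positive solution with zero boundary values for every $f>0$. The two slopes can be prescribed by concentrating $f$ near the ends.

We may therefore shrink $I$ to a very short interval. On it we may take $\phi$ to be the parabola with the required boundary behavior, which defines a round $S^2$. Its second derivative is so negative that $\mathcal L\phi>0$ persists while $h$ is deformed linearly to a constant. The result is a product of round metrics.
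\end{proof}

\end{document}
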